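\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Formation of soliton-like waves]{Formation of soliton-like waves for dispersion generalized Benjamin-Ono equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the large time behavior of solutions of arbitrary size for the non-integrable equations that lie between Benjamin-Ono and KdV. We prove that no nonzero localized datum with nonnegative integral disperses, however small it is. A fixed part of the solution travels to the right at positive speed, and it approaches a non-radiating solution along a sequence of times. The same holds on an open dense subset of the energy space. The proof rests on a quartic inequality which shows that the energy flux has a sign, although the equation is focusing.
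\end{abstract}
\maketitle

\section{Introduction}

This paper is about real solutions of the initial value problem
\begin{equation}\label{ivp}
\left\{\begin{array}{l}
\partial_tu=\partial_x(D^\alpha u-u^2),\\
u(x,0)=u_0(x),\qquad x\in\R,\ t\in\R,
\end{array}\right.
\end{equation}
where $D^\alpha$ has symbol $|\xi|^\alpha$ and $1<\alpha<2$. The substitution $u(x,t)=-\frac12U(-x,t)$, $\alpha=1+a$, turns \eqref{ivp} into the equation studied by Colliander, Kenig and Staffilani \cite{CKS}. The limits $\alpha=1$ and $\alpha=2$ are the Benjamin-Ono and KdV equations, which are integrable. In between, the known conserved quantities are
\[
I_1=\int u\,dx,\qquad I_2=\int u^2\,dx,\qquad
I_3=\frac12\int|D^{\alpha/2}u|^2\,dx-\frac13\int u^3\,dx .
\]
The energy space is $H^{s_*}$, where $s_*=\alpha/2>1/2$.

In \cite{CKS} the problem was solved locally in time in a weighted energy space. Global well-posedness in $L^2$ was later proved by Herr, Ionescu, Kenig and Koch \cite{HIKK}, and Ai and Liu \cite{AL} obtained local well-posedness in $H^s$ for $s>\frac34(1-\alpha)$. We shall use the following result of Molinet and Vento \cite{MV}. For each $u_0\in H^{s_*}$ there is a solution $u\in C(\R;H^{s_*})$, which is unique in $L^\infty_{\rm loc}(\R;H^{s_*})$. It depends continuously on $u_0$, belongs to $C(\R;H^\infty)$ if $u_0\in H^\infty$, and conserves $I_2$ and $I_3$. In particular it is bounded in $H^{s_*}\subset L^\infty$.

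The next question is what these solutions do as $t\to\infty$. With our signs, linear waves move to the left, while the solitary waves $Q_c(x-ct)$ are positive and move to the right. Solutions are expected to resolve into waves of these two kinds, and an initial elevation is expected always to produce a solitary wave. We summarize what is known.

\smallskip
\noindent\underline{$\alpha=2$:} Solitons correspond to the eigenvalues of $-\partial_x^2-u_0/3$, and their emergence was proved by Eckhaus and Schuur \cite{ES}. An eigenvalue exists whenever $u_0\neq0$ is localized and $I_1\geq0$, see \cite{Si}. For small data, Ifrim, Koch and Tataru \cite{IKT} proved linear decay up to the time at which solitons can appear.

\smallskip
\noindent\underline{$\alpha=1$:} Ifrim and Tataru \cite{IT} proved linear decay for small data on an exponentially long time scale. Gassot, G\'erard and Miller \cite{GGM} proved soliton resolution for a large class of data by using the integrable structure.

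\smallskip
\noindent\underline{$1<\alpha<2$:} No associated spectral problem is known. The solitary waves exist and are orbitally stable and nondegenerate \cite{W}, \cite{FL}, and multi-solitons have been constructed \cite{E}. For general solutions, Linares, Mendez and Ponce \cite{LMP} proved decay along a sequence of times in regions of size about $t/\log t$, assuming bounds in $H^1\cap L^1$. A solution with $I_3<0$ obviously cannot decay, but small multiples of any nonzero datum have $I_3>0$. We know of no earlier result that decides whether such solutions disperse.

\smallskip
We show here that the KdV criterion $I_1\geq0$ does not depend on integrability. Our data lie in the space introduced in \cite{CKS}.

\begin{definition}
$F^{s_*}$ is the completion of the real Schwartz functions in the norm $\|f\|_{H^{s_*}}+\|xf\|_{H^{-s_*}}$.
\end{definition}

On this space $I_1$ is a continuous functional and $\int|x|f^2<\infty$, see Lemma \ref{lemF}. We write $x_+=\max(x,0)$.

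\begin{definition}\label{defemit}
A nonzero solution $v\in C(\R;H^{s_*})$ is \emph{soliton-like} if there is a function $x(t)$, with $\liminf_{t\to\infty}x(t)/t>0$, such that $\{v(\cdot+x(t),t):t\in\R\}$ is precompact in $H^{s_*}$. A solution $u$ \emph{emits a soliton-like wave} if the following two properties hold for some $c>0$.
\begin{enumerate}
\item[(i)] $\displaystyle\liminf_{t\to\infty}\int_{x>ct}u_+^3(x,t)\,dx>0$.
\item[(ii)] There are $t_n\to\infty$, $x_n\geq ct_n$ and a soliton-like solution $v$ of negative energy such that $u(\cdot+x_n,t+t_n)\rightharpoonup v(t)$ in $H^{s_*}$ for every $t\in\R$.
\end{enumerate}
\end{definition}

Property (i) bounds the $L^2$ and $L^\infty$ norms of $u(t)$ on $\{x>ct\}$ from below for all large times. Our main result is the following.

\begin{theorem}\label{main}
Let $1<\alpha<2$ and let $u_0\in F^{s_*}$ satisfy $u_0\neq0$ and $\int u_0\geq0$. Then the solution of \eqref{ivp} emits a soliton-like wave.
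\end{theorem}

It is a consequence of a dichotomy that holds for all data in $F^{s_*}$.

\begin{theorem}\label{dich}
Let $1<\alpha<2$ and $u_0\in F^{s_*}$, $u_0\neq0$. Exactly one of the following holds.
\begin{enumerate}
\item[(A)] The solution leaves the right half-line: $\int x_+u^2(x,t)\,dx\to0$ as $t\to\infty$.
\item[(B)] The solution emits a soliton-like wave.
\end{enumerate}
In case {\rm(A)} we have $I_1<0$. If $\|u(t)\|_{L^\infty}\to0$ as $t\to\infty$, then $I_3>0$ and
\begin{equation}\label{sumrule}
I_1\leq-\frac{I_2^2}{2(1+\alpha)I_3}.
\end{equation}
\end{theorem}

\begin{corollary}\label{generic}
Let $1<\alpha<2$. There is an open dense subset of $H^{s_*}$, containing all data of negative energy, on which the solution emits a soliton-like wave. In particular, the data whose solutions tend to zero in $L^\infty$ form a nowhere dense set.
\end{corollary}

\begin{remark}
Theorem \ref{main} applies to $\eps\varphi$ for every nonzero Schwartz function $\varphi$ with $\int\varphi\geq0$ and every $\eps>0$. Hence no assumption of smallness, smoothness, decay or vanishing moments on the data can yield global dispersive decay, scattering or modified scattering for \eqref{ivp}. The symmetry $(x,t)\mapsto(-x,-t)$ gives the corresponding statements as $t\to-\infty$.
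\end{remark}

\begin{remark}
These results fall short of soliton resolution in two respects. We do not prove that $v$ is one of the waves $Q_c$, which would require a Liouville theorem for large solutions. We also do not describe the solution in the region $x<0$.
\end{remark}

Here is the idea of the proof. The flux of $I_1$ is $u^2-D^\alpha u$, and the linear term is negligible at the scale $|x|\sim t^{1/2}$ because $\alpha>1$. The convexity argument behind the Hopf--Lax formula \cite{H} then shows that a positive amount of $I_1$ travels a distance $t^{1/2}$ to the right. This alone is compatible with decay, as the viscous Burgers equation shows. We have to exclude that radiation acts as a viscosity. To this end we prove that the energy on a right half-line is almost decreasing in time. If its limit is negative, we obtain (B). Otherwise it is almost nonnegative at all times. A virial identity then gives (A), and the transport just described becomes impossible.

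Almost monotone quantities on half-lines were used near solitary waves by Martel and Merle \cite{MM}, and for nonlocal dispersion by Kenig and Martel \cite{KM} and by Kenig, Martel and Robbiano \cite{KMR}. There the nonlinear terms are controlled because the solution is small where the weight varies. For large solutions of defocusing equations, energy fluxes enter the monotonicity formulas of Tao \cite{T} and of Kim and Kwon \cite{KK}; see \cite{CLS} for defocusing equations with fractional dispersion. The flux of $I_1$ was used to prove local decay by Mu\~noz and Ponce \cite{MP} and in \cite{LMP}. We need the sign of the energy flux for large solutions of a focusing equation, and this is Proposition \ref{quartic}.

Section \ref{linear} contains weighted commutator estimates. Section \ref{nonlinear} contains the quartic inequality and the monotonicity formulas. The theorems are proved in Section \ref{proof}, and three auxiliary lemmas are collected in Section \ref{appendix}.

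\section{The linear estimates}\label{linear}

We write $L=D^\alpha$ and $\jb x=(1+x^2)^{1/2}$. The norm and the pairing of $L^2(\R)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. Let
\[
\chi=\frac12+\frac1\pi\arctan x,\quad \psi=\chi^2,\quad\phi=\chi^4,\quad
\omega=(\phi')^{1/2},\quad\Phi(x)=\int_{-\infty}^x\phi .
\]
Then $\chi\sim1$ for $x\geq0$, $\chi\sim\jb x^{-1}$ for $x\leq0$, and $\omega\sim\chi^{3/2}\jb x^{-1}$. Therefore
\begin{equation}\label{weights}
\begin{gathered}
\jb x^{-1}\lesssim\chi(x)\lesssim\jb{x-y}\chi(y),\qquad 2\psi\psi'=\omega^2,\\
\psi'\lesssim\omega,\qquad\jb x\omega\lesssim\chi,\qquad\psi/\omega\lesssim\jb x .
\end{gathered}
\end{equation}

\begin{lemma}\label{comm}
For $u\in H^\infty$ set $\mathcal B(u)=\|\omega u\|_{H^{\alpha-1}}+\|\chi u\|$ and
\[
\mathcal Ru=\partial_x\big(\psi[L,\psi]u\big)-\frac\alpha2\omega^2Lu .
\]
Let $\eps>0$, $\zeta\in C_0^\infty(\R)$ and $\zeta_z=\zeta(\cdot-z)$. Then
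\begin{align}
\mathcal B(u)&\leq\eps\|\omega Lu\|+C_\eps\|\chi u\|,\label{c1}\\
\|[L,\psi]u\|+\|\omega^{-1}\mathcal Ru\|&\leq C\,\mathcal B(u),\label{c2}\\
\int\omega(z)^2\|[L,\zeta_z]u\|^2\,dz&\leq C_\zeta\,\mathcal B(u)^2 .\label{c3}
\end{align}
\end{lemma}

\begin{proof}
Split $L=L_0+L_1$ with a smooth frequency cutoff, so that the symbol $\ell_1$ of $L_1$ vanishes for $|\xi|\leq1$ and equals $|\xi|^\alpha$ for $|\xi|\geq2$. Lemma \ref{calculus} applies to $L_1$. The convolution kernels of $L_0$ and $\partial_xL_0$ are $O(\jb x^{-1-\alpha})$ and $O(\jb x^{-2-\alpha})$. Since $\jb x^{-\alpha}$ is integrable, \eqref{weights} and Young's inequality give
\begin{equation}\label{low}
\|\chi L_0u\|\lesssim\|\chi u\| .
\end{equation}

From $L_1(\omega u)=\omega Lu-\omega L_0u+[L_1,\omega]u$ we get $\|\omega u\|_{H^\alpha}\lesssim\|\omega Lu\|+\mathcal B(u)$. Interpolating $H^{\alpha-1}$ between $L^2$ and $H^\alpha$ gives \eqref{c1}.

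The bound for $[L,\psi]u$ follows from \eqref{low} and from Lemma \ref{calculus} with $k=1$ and $g=\omega$. Next we have
\[
\mathcal Ru=\psi'[L,\psi]u+\psi\big([\partial_xL,\psi]-(1+\alpha)\psi'L\big)u .
\]
The first term is acceptable because $\psi'\lesssim\omega$. In the second term consider first $L_1$. Since $(\xi\ell_1)'-(1+\alpha)\ell_1\in C_0^\infty$, Lemma \ref{calculus} with $k=2$, $g=\psi'$ and $h=\psi/\omega$ bounds its contribution by $C\|\omega u\|_{H^{\alpha-1}}$. For $L_0$, the term $\omega^{-1}\psi\psi'L_0u$ is covered by \eqref{low}. To treat the commutator, note that $|\chi(x)-\chi(y)|\lesssim|x-y|/\jb x$, as one sees by comparing $|x-y|$ with $\jb x/2$. Hence
\[
\frac{\psi(x)}{\omega(x)}\,|\psi(x)-\psi(y)|\lesssim|x-y|\big(\chi(x)+\chi(y)\big)\lesssim\jb{x-y}^2\chi(y).
\]
The kernel of $\omega^{-1}\psi[\partial_xL_0,\psi]$ is thus $O(\jb{x-y}^{-\alpha}\chi(y))$, and \eqref{c2} follows.

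The contribution of $L_0$ to \eqref{c3} is at most $C(\|\omega u\|^2+\|\omega L_0u\|^2)$, by Fubini's theorem. For $L_1$ we apply Lemma \ref{calculus} to $f=\omega(z)\zeta_z$ with $k=1$ and $g=\omega\jb{\cdot-z}^{-1}$. The constants are uniform in $z$. It remains to use
\[
\int\|\jb{\cdot-z}^{-1}\omega u\|_{H^s}^2\,dz\lesssim\|\omega u\|_{H^s}^2 ,
\]
which is clear for $s=0,1$ and follows for $s=\alpha-1$ by interpolation.
\end{proof}

The operator $L$ is convolution with a homogeneous distribution $\mathcal K$, equal to $-c_\alpha|x|^{-1-\alpha}$ away from the origin. If $g$ is smooth and all its derivatives of order at least one are bounded, we set
\begin{gather*}
d_g(x,y)=\frac{g(x)-g(y)}{x-y}-\frac{g'(x)+g'(y)}2,\\
\mathcal F_g(u)=\langle g'u,Lu\rangle-c_\alpha\iint\frac{d_g(x,y)}{|x-y|^{1+\alpha}}u(x)u(y)\,dx\,dy .
\end{gather*}
Since $|d_g|\lesssim\|g'\|_{C^2}\min(1,|x-y|^2)$, we have $|\mathcal F_g(u)|\lesssim\|g'\|_{C^2}\|u\|_{H^{s_*}}^2$.

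\begin{lemma}\label{masscomm}
If $g$ is also bounded and $u\in H^\infty$, then $2\langle gu,\partial_xLu\rangle=-(1+\alpha)\mathcal F_g(u)$. Moreover, for $u\in H^{s_*}$,
\begin{equation}\label{c4}
\big|\mathcal F_\Phi(u)-\|D^{s_*}(\psi u)\|^2\big|\lesssim\|\chi u\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $2\langle gu,\partial_xLu\rangle=-\langle u,[\partial_xL,g]u\rangle$. Because $x\mathcal K'=-(1+\alpha)\mathcal K$, the kernel of $[\partial_xL,g]$ is $(1+\alpha)\mathcal K(x-y)\frac{g(x)-g(y)}{x-y}$. This gives the identity. The quadratic form in \eqref{c4} has kernel
\[
-c_\alpha|x-y|^{-1-\alpha}\Big(d_\Phi(x,y)+\tfrac12\big(\psi(x)-\psi(y)\big)^2\Big).
\]
For $|x-y|\leq1$ the bracket is $O(|x-y|^2\chi(x)\chi(y))$. For $|x-y|\geq1$ it is $O(\phi(x)+\phi(y))$, which is $O(|x-y|\chi(x)\chi(y))$ by \eqref{weights}. The function $\min(|x|^{1-\alpha},|x|^{-\alpha})$ is integrable, so \eqref{c4} follows.
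\end{proof}

\section{The nonlinear estimates}\label{nonlinear}

We state the two estimates on which the paper depends and then prove them.

\begin{proposition}\label{quartic}
Let $1<\alpha<2$. There is $\theta<2\sqrt{1+\alpha}/(2+\alpha)$ such that, for all real $u\in H^\infty$,
\begin{equation}\label{angle}
\Big|\int u^2Lu\,dx\Big|\leq\theta\,\|Lu\|\,\|u^2\| .
\end{equation}
Consequently there is $c_0>0$ such that
\begin{equation}\label{flux}
\int\big((1+\alpha)(Lu)^2-(2+\alpha)u^2Lu+u^4\big)\,dx\geq2c_0\int\big((Lu)^2+u^4\big)\,dx .
\end{equation}
\end{proposition}

For $R>0$ and $X\in\R$ write $f_{R,X}(x)=f((x-X)/R)$, and define
\begin{gather*}
E_{R,X}=\frac12\|D^{s_*}(\psi_{R,X}u)\|^2-\frac13\int\phi_{R,X}u^3,\\
P_{R,X}=R\int\Phi_{R,X}u^2,\qquad m_{R,X}=\int\chi_{R,X}^2u^2 .
\end{gather*}

\begin{proposition}\label{mono}
Let $u\in C(\R;H^{s_*})$ solve \eqref{ivp}. Let $X\in\R$, and let $R=R(t)>0$ be a $C^1$ function on an interval with $0\leq R'\leq R^{-\alpha}$. Then, in the sense of distributions,
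\begin{equation}\label{monoE}
\frac d{dt}E_{R,X}+\frac{c_1}R\int\omega_{R,X}^2u^4\leq CR^{-1-2\alpha}m_{R,X}.
\end{equation}
If $\int|x|u_0^2<\infty$, then $\int|x|u^2$ is locally bounded in time, and
\begin{align}
\frac d{dt}P_{R,X}&\leq-4E_{R,X}+CR^{-\alpha}m_{R,X},\label{monoP}\\
\frac d{dt}\int xu^2&=-2(1+\alpha)I_3-\frac{2(\alpha-1)}3\int u^3 .\label{virial}
\end{align}
The constants $c_1,C>0$ depend only on $\alpha$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{quartic}]
We shall replace $u^2$ in \eqref{angle} by another quadratic expression, which has the same pairing with $Lu$ and a smaller norm. Write $u(x)=\int e^{ix\xi}\hat u(\xi)\,d\xi$. For a real even symbol $b$ put
\[
b[u](x)=\iint e^{ix(\xi_1+\xi_2)}b(\xi_1,\xi_2)\hat u(\xi_1)\hat u(\xi_2)\,d\xi_1\,d\xi_2 ,
\]
and let $\Lambda_k(\sigma)=2\pi\int_{\xi_1+\dots+\xi_k=0}\sigma\prod_j\hat u(\xi_j)$. Thus $\Lambda_k(1)=\int u^k$, and $\Lambda_k(\sigma)$ depends only on the symmetrization of $\sigma$. We ignore null sets of frequencies. Let
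\[
\vartheta(\xi_1,\xi_2)=\frac{\min(|\xi_1|,|\xi_2|)}{|\xi_1+\xi_2|}\quad\text{if }\xi_1\xi_2>0,\qquad\vartheta(\xi_1,\xi_2)=0\quad\text{otherwise}.
\]

\noindent{\bf Step 1:} \emph{$\int u^4$ as a sum of squares.}
For $y>0$ and $0<s<1/2$ define
\[
p_y=|\xi_1+\xi_2|^{1/2}e^{-y(|\xi_1|+|\xi_2|)},\qquad q_s=\mathbf 1_{\{\vartheta>s\}},
\]
and set $A=\int_0^\infty\|p_y[u]\|^2dy$ and $B=\int_0^{1/2}\|q_s[u]\|^2ds$. We claim the following identity of Hardy--Stein type:
\begin{equation}\label{sos}
A+B=\frac13\int u^4 .
\end{equation}
Let $\xi_1+\dots+\xi_4=0$ and $\Sigma=\sum_j|\xi_j|$. Put $\mu=\min_j|\xi_j|$ if exactly two of the $\xi_j$ are positive, and $\mu=0$ otherwise. Then
\begin{equation}\label{four}
\Sigma=|\xi_1+\xi_2|+|\xi_1+\xi_3|+|\xi_1+\xi_4|+2\mu .
\end{equation}
Both sides are symmetric and even, so two cases suffice. If $\xi_1,\xi_2,\xi_3>0$, both sides equal $2(\xi_1+\xi_2+\xi_3)$. If $\xi_1,\xi_2>0>\xi_3,\xi_4$ and $\mu=\xi_1$, the right side is $(\xi_1+\xi_2)+(|\xi_3|-\xi_1)+(|\xi_4|-\xi_1)+2\xi_1=\Sigma$.

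Integrating in $y$ and $s$ we find
\[
A=\Lambda_4\big(|\xi_1+\xi_2|/\Sigma\big),\qquad
B=\Lambda_4\big(\min\{\vartheta(\xi_1,\xi_2),\vartheta(\xi_3,\xi_4)\}\big).
\]
The last symbol equals $2\mu/\Sigma$ if $\xi_1\xi_2>0$ and $\xi_3\xi_4>0$, and it vanishes otherwise. When $\mu>0$, exactly one of the three pairings of the frequencies has this property. So its symmetrization is $2\mu/(3\Sigma)$, and \eqref{sos} follows from \eqref{four}.

\smallskip
\noindent{\bf Step 2:} \emph{The replacement.}
Let $r(s)=s^\alpha(1-s)+s(1-s)^\alpha$ and
\[
b=b_0+b_1,\qquad b_0=\frac{2|\xi_1+\xi_2|}{|\xi_1|+|\xi_2|+|\xi_1+\xi_2|},\qquad b_1=r(\vartheta).
\]
We claim that $\langle Lu,b[u]\rangle=\langle Lu,u^2\rangle$. After symmetrization this amounts to
\[
|\xi_1|^\alpha b(\xi_2,\xi_3)+|\xi_2|^\alpha b(\xi_1,\xi_3)+|\xi_3|^\alpha b(\xi_1,\xi_2)=\sum_j|\xi_j|^\alpha
\]
for $\xi_1+\xi_2+\xi_3=0$. By symmetry and homogeneity we may take the frequencies to be $s$, $1-s$, $-1$ with $0<s\leq1/2$. The left side is then
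\[
s^{1+\alpha}+(1-s)^{1+\alpha}+1+r(s)=s^\alpha+(1-s)^\alpha+1,
\]
as required.

With $\eta=\xi_1+\xi_2$ we have
\[
b_0=\int_0^\infty2|\eta|^{1/2}e^{-y|\eta|}\,p_y\,dy,\qquad b_1=\int_0^{1/2}r'(s)\,q_s\,ds .
\]
The Cauchy--Schwarz inequality at each fixed $\eta$ and Plancherel's theorem give $\|b_0[u]\|^2\leq2A$ and $\|b_1[u]\|^2\leq\Gamma B$, where $\Gamma=\int_0^{1/2}r'(s)^2ds$. By \eqref{sos},
\[
\|b[u]\|^2\leq\big(\sqrt{2A}+\sqrt{\Gamma B}\big)^2\leq(2+\Gamma)(A+B)=\frac{2+\Gamma}3\int u^4 .
\]
So \eqref{angle} holds with $\theta^2=(2+\Gamma)/3$.

\smallskip
\noindent{\bf Step 3:} \emph{The constant.}
Let $f(s)=s^\alpha(1-s)$, so that $r(s)=f(s)+f(1-s)$. By symmetry and an integration by parts,
\begin{align*}
\Gamma&=\int_0^1f'(s)^2\,ds-\int_0^1f''(s)f(1-s)\,ds\\
&=\frac\alpha{4\alpha^2-1}+(1+2\alpha-\alpha^2)\int_0^1s^\alpha(1-s)^\alpha\,ds .
\end{align*}
The first term is at most $1/(3\alpha)$. The last integral is at most $4^{1-\alpha}/6\leq1/(6\alpha)$. Hence $\Gamma\leq(3+2\alpha-\alpha^2)/(6\alpha)$, and
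\[
\frac{12(1+\alpha)}{(2+\alpha)^2}-(2+\Gamma)\geq
\frac{(\alpha-1)(2-\alpha)(6+7\alpha-\alpha^2)}{6\alpha(2+\alpha)^2}>0 .
\]
This is the stated bound on $\theta$. It says that the form $(1+\alpha)y^2-(2+\alpha)\theta yz+z^2$ is positive definite, which gives \eqref{flux}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mono}]
We first localize \eqref{flux}. For real $u\in H^\infty$ let $w=Lu-u^2$ and $\mathcal D=\|\omega Lu\|^2+\|\omega u^2\|^2$. The integrand on the left of \eqref{flux} is $w^2+\alpha wLu$. We claim that
\begin{equation}\label{locflux}
\int\omega^2(w^2+\alpha wLu)\geq\frac{c_0}2\mathcal D-C\|\chi u\|^2 .
\end{equation}
For small $h>0$ choose $\zeta\in C_0^\infty(-h,h)$ with $0\leq\zeta\leq1$ and $\int\zeta^4\geq2h(1-h)$. Apply \eqref{flux} to $\zeta_zu$ and write $L(\zeta_zu)=\zeta_zLu+[L,\zeta_z]u$. By Young's inequality,
\begin{multline*}
\int\big((1+\alpha)\zeta_z^2(Lu)^2-(2+\alpha)\zeta_z^3u^2Lu+\zeta_z^4u^4\big)\\
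\geq c_0\int\big(\zeta_z^2(Lu)^2+\zeta_z^4u^4\big)-C\|[L,\zeta_z]u\|^2 .
\end{multline*}
Multiply by $\omega(z)^2/(2h)$ and integrate in $z$. Since $|\omega'|\lesssim\omega$, we have
\[
\frac1{2h}\int\omega(z)^2\zeta_z(x)^k\,dz=(1+O(h))\,\omega(x)^2,\qquad k=2,3,4 .
\]
By \eqref{c3}, the left side of \eqref{locflux} is therefore at least $(c_0-Ch)\mathcal D-C_h\mathcal B(u)^2$. We fix $h$ small and use \eqref{c1} to obtain \eqref{locflux}.

We now prove \eqref{monoE}. Its integrated form is stable under limits in $C([-T,T];H^{s_*})$, so we may assume $u_0\in H^\infty$. The hypotheses and the inequalities \eqref{monoE}, \eqref{monoP} are invariant under translations and under the scaling $u\mapsto\lambda^\alpha u(\lambda x,\lambda^{1+\alpha}t)$. So we may also assume that $X=0$, and that $R=1$ and $0\leq R'\leq1$ at the time considered.

The gradient of $E_{1,0}$ is $\phi w+\psi[L,\psi]u$, and $\partial_tu=\partial_xw$. Hence
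\begin{align*}
\frac d{dt}E_{R,0}={}&-\frac12\int\omega^2(w^2+\alpha wLu)-\langle\mathcal Ru,w\rangle\\
&-R'\Big(\frac12\langle x\omega u,\omega Lu\rangle+\langle x\psi'u,[L,\psi]u\rangle-\frac13\langle x\omega u,\omega u^2\rangle\Big).
\end{align*}
By \eqref{weights} and \eqref{c2}, the terms after the first are bounded by $C\mathcal B(u)\mathcal D^{1/2}+C\mathcal B(u)^2$. By \eqref{c1} this is at most $\eps\mathcal D+C_\eps\|\chi u\|^2$ for any $\eps>0$. Together with \eqref{locflux} this proves \eqref{monoE}.

For bounded $g$, Lemma \ref{masscomm} and approximation of the data give
\begin{equation}\label{massflux}
\frac d{dt}\int gu^2=-(1+\alpha)\mathcal F_g(u)+\frac43\int g'u^3 .
\end{equation}
If only the derivatives of $g$ are bounded, we apply the integrated form of \eqref{massflux} to $n\tanh(g/n)$ and let $n\to\infty$. For $g=\jb x$, monotone convergence shows that $\int\jb xu^2$ is locally bounded in time. Dominated convergence then gives \eqref{massflux} for all such $g$. The choice $g=x$, for which $d_g=0$, is \eqref{virial}.

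Finally we normalize $R$ and $X$ as above and put $K=\|D^{s_*}(\psi u)\|^2$. Then \eqref{massflux} and \eqref{c4} give
\[
\frac d{dt}P_{R,0}\leq-(1+\alpha)K+\frac43\int\phi u^3+C\|\chi u\|^2+R'\int(\Phi-x\phi)u^2 .
\]
The first two terms add up to $-(\alpha-1)K-4E_{1,0}$. Also $\Phi-x\phi=-\int_{-\infty}^xz\phi'(z)\,dz\leq C\chi^2$. This proves \eqref{monoP}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{dich}}\label{proof}

Let $\beta=1/(1+\alpha)$. The function $R(t)=t^\beta$ is admissible in Proposition \ref{mono}. For $t\geq1$ we write $E_X(t)$, $P_X(t)$ and $m_X(t)$ for the corresponding quantities. Then
\begin{equation}\label{ode}
E_X'\leq Ct^{\beta-2}m_X,\qquad P_X'\leq-4E_X+Ct^{\beta-1}m_X,\qquad m_X\leq I_2 .
\end{equation}
The kernel of $[D^{s_*},\psi_{R,X}]$ is bounded by $C\min(1,|x-y|/R)|x-y|^{-1-s_*}$, so this operator has norm $O(R^{-s_*})$ on $L^2$. Hence, uniformly in $X$,
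\begin{equation}\label{density}
E_X(t)=\int\phi_{t^\beta,X}\Big(\frac12|D^{s_*}u|^2-\frac13u^3\Big)+o(1)\qquad\text{as }t\to\infty .
\end{equation}

Since $E_X$ is bounded and $t^{\beta-2}$ is integrable, the limit
\[
\mathcal S(u_0)=\lim_{t\to\infty}E_X(t)
\]
exists for every $u_0\in H^{s_*}$. By \eqref{density} it does not depend on $X$. By \eqref{ode}, there is $C$ depending only on $\alpha$ such that
\begin{equation}\label{inf}
\mathcal S(u_0)=\inf_{t\geq1}\big(E_X(t)+Ct^{\beta-1}I_2\big).
\end{equation}
So $\mathcal S$ is upper semicontinuous on $H^{s_*}$. Letting $X\to-\infty$ and then $t\to\infty$ in the upper bound given by \eqref{inf}, we also get $\mathcal S\leq I_3$. The sign of $\mathcal S$ decides between (A) and (B). In the rest of this section constants may depend on $u$.

\begin{proposition}\label{negative}
If $u_0\in H^{s_*}$ and $\mathcal S(u_0)<0$, then $u$ emits a soliton-like wave.
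\end{proposition}

\begin{proof}
{\bf Step 1:} \emph{Property} (i).
Fix a small $c>0$ and let $T$ be large. Integrate \eqref{monoE} over $[T/2,T]$ with $R=cT$ and $X=0$. This gives $\int_{T/2}^T\int_{|x|\leq3cT}u^4\leq CcT$, where $C$ does not depend on $c$. By the Cauchy--Schwarz inequality there is $t'\in[T/2,T]$ with
\[
\int_{|x|\leq3cT}|u(x,t')|^3\,dx\leq C\sqrt c .
\]
Let $X=2cT$ and $R=(t')^\beta$. The function $\phi_{R,0}-\phi_{R,X}$ takes values in $[0,1]$ and is uniformly $o(1)$ on $|x|>3cT$. So \eqref{density} gives $E_X(t')\leq E_0(t')+C\sqrt c+o(1)$. Using \eqref{ode} on $[t',T]$, we obtain
\begin{equation}\label{fast}
\limsup_{T\to\infty}E_{2cT}(T)\leq\mathcal S(u_0)+C\sqrt c<0
\end{equation}
if $c$ is small. Since $E_{2cT}(T)\geq-\frac13\int_{x>cT}u_+^3(x,T)\,dx-o(1)$, property (i) follows.

\smallskip
\noindent{\bf Step 2:} \emph{Property} (ii).
We extract a minimal element, in the manner of Kenig and Merle \cite{KMe}. The flow is weakly continuous on bounded subsets of $H^{s_*}$. Indeed, if the data converge weakly, a subsequence of the solutions converges locally uniformly to a solution in $L^\infty(\R;H^{s_*})$, and uniqueness identifies the limit.

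Let $\mathcal L$ be the set of weak limits of sequences $u(\cdot+x_n,t_n)$ with $t_n\to\infty$ and $\liminf x_n/t_n\geq2c$. It is bounded, and it is invariant under translations and under the flow. A diagonal argument shows that it is weakly closed. Apply Lemma \ref{profiles} to $f_n=u(n)$ and $\varphi_n=\phi_{n^\beta,2cn}$. By \eqref{density} and \eqref{fast}, some profile has $\lambda_j>0$ and $I_3(V^j)<0$. The condition $\lambda_j>0$ forces $x_n^j\geq2cn-O(n^\beta)$, so $V^j\in\mathcal L$. Therefore
\[
\kappa=\sup\{-I_3(f)/I_2(f):f\in\mathcal L,\ f\neq0\}
\]
is positive. It is finite because $-I_3(f)\leq\frac13\|f\|_{L^\infty}I_2(f)$.

The functional $\mathcal H=I_3+\kappa I_2$ is nonnegative on $\mathcal L$. Let $\mathcal Z$ be the set of its zeros in $\mathcal L\setminus\{0\}$. Suppose that $f_n\in\mathcal L\setminus\{0\}$ and $-I_3(f_n)/I_2(f_n)\to\kappa$. Then $\mathcal H(f_n)\to0$ and $\liminf\|f_n\|_{L^\infty}\geq3\kappa$. Lemma \ref{profiles} with $\varphi_n=1$ gives profiles $V^j\in\mathcal L$ with $V^1\neq0$ and $\sum_j\mathcal H(V^j)\leq0$. So every nonzero profile belongs to $\mathcal Z$. In particular $\mathcal Z$ is not empty.

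Elements of $\mathcal Z$ are bounded in $H^{s_*}$ and satisfy $\|f\|_{L^\infty}\geq3\kappa$. Hence $\mu=\inf_{\mathcal Z}I_2>0$. Choose $v_0\in\mathcal Z$ with $I_2(v_0)<2\mu$, and let $v$ be the solution with this datum. Its orbit lies in $\mathcal Z$. By the previous paragraph, a subsequence of any sequence $v(\tau_n)$ has exactly one nonzero profile $V^1$. Then $\int v(\tau_n)^3\to\int(V^1)^3$, while $\mathcal H(v(\tau_n))=\mathcal H(V^1)=0$. So the quadratic parts of $\mathcal H$ converge, and $v(\cdot+x_n^1,\tau_n)\to V^1$ strongly in $H^{s_*}$.

It follows that $\{v(\cdot+x(t),t)\}$ is precompact if $x(t)$ is a point where $|v(t)|$ is maximal. Finally $\mathcal S(v_0)\leq I_3(v_0)<0$. Step 1 applied to $v$, together with precompactness, gives $\liminf x(t)/t>0$.
\end{proof}

From now on $u_0\in F^{s_*}$. By Lemma \ref{lemF}, the function $U_0(x)=\int_x^\infty u_0$ is bounded and continuous, with limits $0$ at $+\infty$ and $I_1$ at $-\infty$. For $t\geq0$ and $Y\geq1$ set
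\[
M(t)=\int x_+u^2(x,t)\,dx,\qquad N(Y)=\frac1Y\int_0^{Y^2}m_{Y,0}\,dt .
\]
We note that
\begin{equation}\label{scales}
m_{R,0}\leq4m_{Y,0}\qquad\text{for }0<R\leq Y .
\end{equation}
The next lemma expresses the transport of $I_1$ to the right.

\begin{lemma}\label{hopf}
Let $\varrho\in C_0^\infty(-2,2)$ be nonnegative and nonzero, and let $\lambda\geq1$. For $Y\geq1$ and $T=\lambda Y^2$,
\begin{multline}\label{hl}
\int\varrho(z)\big(U_0(Yz)-U_0(Yz+3Y)\big)\,dz+\frac1Y\int_0^T\!\!\int\varrho(x/Y)u^2\,dx\,dt\\
\leq\frac9{4\lambda}\int\varrho+\frac C{Y^2}\int_0^{2T}M(t)\,dt+CY^{1-\alpha}N(\sqrt{2\lambda}\,Y)^{1/2},
\end{multline}
where $C$ depends only on $\alpha$, $\varrho$ and $\lambda$.
\end{lemma}

\begin{proof}
Let $\rho_X=Y^{-1}\varrho_{Y,X}$. We define an averaged primitive of $u$ by
\[
\mathcal U(X,t)=\int\rho_XU_0\,dx+\int_0^t\!\!\int\big(\rho_Xu^2-uL\rho_X\big)\,dx\,dt' .
\]
This function is $C^1$, and \eqref{ivp} gives $\partial_X\mathcal U=-\int\rho_Xu(t)\,dx$. Since $|L\varrho|\lesssim\jb z^{-2}$, for $0\leq X\leq3Y$ we have
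\[
\Big|\int uL\rho_X\Big|\leq e(t):=CY^{-1/2-\alpha}m_{Y,0}^{1/2}.
\]
By the Cauchy--Schwarz inequality and \eqref{scales}, $\int_0^{2T}e\,dt$ is bounded by the last term of \eqref{hl}.

Let $k=\int\varrho$. The Cauchy--Schwarz inequality also gives
\[
\partial_t\mathcal U\geq k^{-1}(\partial_X\mathcal U)^2-e(t),\qquad0\leq X\leq3Y .
\]
Along the segment from $(0,T)$ to $(3Y,2T)$, the time derivative of $\mathcal U$ is therefore at least $-\frac k4(3Y/T)^2-e(t)$. Thus
\[
\mathcal U(0,T)\leq\mathcal U(3Y,2T)+\frac{9k}{4\lambda}+\int_T^{2T}e\,dt .
\]
Insert the definition of $\mathcal U$ on both sides. Since $\rho_{3Y}$ is supported in $x\geq Y$, we have $\rho_{3Y}\leq CY^{-2}x_+$, and \eqref{hl} follows.
\end{proof}

\begin{proposition}\label{nonnegative}
Let $u_0\in F^{s_*}$, $u_0\neq0$ and $\mathcal S(u_0)\geq0$. Then $M(t)\to0$ as $t\to\infty$. Moreover the finite number
\[
J=2(1+\alpha)I_3+\frac{2(\alpha-1)}3\limsup_{T\to\infty}\frac1T\int_0^T\!\!\int u^3\,dx\,dt
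\]
is positive, and $I_1\leq-I_2^2/J$.
\end{proposition}

\begin{proof}
Since $\mathcal S\geq0$, the first inequality in \eqref{ode} gives $E_X(t)\geq-C\int_t^\infty s^{\beta-2}m_X(s)\,ds$. We insert this in the second inequality and integrate:
\begin{equation}\label{Pbound}
P_X(T)\leq P_X(1)+C\int_1^\infty\min(s,T)\,s^{\beta-2}m_X(s)\,ds .
\end{equation}
Since $\Phi$ is positive, increasing and convex, $\Phi(y-1)\geq\phi(-1)y_+$. Hence
\begin{equation}\label{MP}
M(t)\leq CP_X(t)\qquad\text{if }0\leq X\leq t^\beta .
\end{equation}

\noindent{\bf Step 1:} \emph{Control of the errors.}
Let $\delta=1-2\beta=(\alpha-1)/(\alpha+1)$. We claim that if $N(Y)\lesssim Y^\nu$ for all $Y\geq1$ and some $0<\nu\leq1$, then the same bound holds with
\[
\nu'=\max(\nu-\delta,\delta/2)\in(0,1)
\]
in place of $\nu$. For $S\geq1$, \eqref{scales} with $Y=\sqrt{2S}$ gives
\begin{equation}\label{block}
\int_S^{2S}s^{\beta-1}m_0(s)\,ds\lesssim S^{\beta-1/2}N(\sqrt{2S})\lesssim S^{(\nu-\delta)/2}.
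\end{equation}
Summing over dyadic $S$ in \eqref{Pbound} and using \eqref{MP}, we get $M(t)\lesssim\jb t^{\nu'/2}$.

Now apply Lemma \ref{hopf} with $\lambda=1$ and $\varrho\geq1$ on $[-1,1]$. The first integral in \eqref{hl} is bounded, and $1-\alpha+\nu/2\leq\nu'$. So $Y^{-1}\int_0^{Y^2}\int_{|x|\leq Y}u^2\lesssim Y^{\nu'}$. Since $\int_{x>Y}u^2\leq M/Y$, we obtain
\[
N_0(Y):=\frac1Y\int_0^{Y^2}\!\!\int_{x>-Y}u^2\,dx\,dt\lesssim Y^{\nu'} .
\]
We have $\chi(x/Y)^2\lesssim\sum_{k\geq0}4^{-k}\mathbf 1_{\{x>-2^kY\}}$, and therefore
\[
N(Y)\lesssim\sum_{k\geq0}2^{-k}N_0(2^kY)\lesssim Y^{\nu'} .
\]
This proves the claim.

Trivially $N(Y)\leq I_2Y$. After finitely many applications of the claim, followed by \eqref{block}, we arrive at
\begin{equation}\label{final}
N(Y)\lesssim Y^{\delta/2},\qquad\int_1^\infty s^{\beta-1}m_0(s)\,ds<\infty .
\end{equation}

\noindent{\bf Step 2:} \emph{$M(t)\to0$.}
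By \eqref{Pbound} and \eqref{MP}, for every $X\geq0$,
\[
\limsup_{t\to\infty}M(t)\leq CP_X(1)+C\int_1^\infty s^{\beta-1}m_X(s)\,ds ,
\]
where $C$ does not depend on $X$. We have $m_X\leq m_0$, and $m_X(s)\to0$ as $X\to\infty$ for each $s$. So the right side tends to zero as $X\to\infty$, by \eqref{final} and dominated convergence.

\smallskip
\noindent{\bf Step 3:} \emph{The sign of $I_1$.}
By \eqref{virial} and Step 2,
\[
\int|x|u^2=2M(t)-\int xu^2\leq Jt+o(t)\qquad\text{as }t\to\infty .
\]
Take $\varrho\geq(1-|z|)_+$ in Lemma \ref{hopf} and fix $\tau>0$. For large $Y$ we have $\tau Y\leq T$, so the second term on the left of \eqref{hl} is at least
\[
\frac1Y\int_0^{\tau Y}\Big(I_2-\frac1Y\int|x|u^2\,dx\Big)\,dt\geq\tau I_2-\frac12J\tau^2-o(1).
\]
As $Y\to\infty$, the first term on the left of \eqref{hl} tends to $I_1\int_{-\infty}^0\varrho$. The last two terms on the right tend to zero, by Step 2 and \eqref{final}. We then let $\lambda\to\infty$, and finally let $\varrho$ tend to $(1-|z|)_+$ in $L^1$. The result is
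\[
I_1+2\tau I_2-J\tau^2\leq0\qquad\text{for all }\tau>0 .
\]
Since $I_2>0$, this forces $J>0$. The choice $\tau=I_2/J$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{dich} and of Corollary \ref{generic}]
Let $u_0\in F^{s_*}$ be nonzero. If $\mathcal S(u_0)<0$, then (B) holds by Proposition \ref{negative}. If $\mathcal S(u_0)\geq0$, then (A) holds and $I_1<0$, by Proposition \ref{nonnegative}. The alternatives exclude each other, because property (i) implies $M(t)\gtrsim t$ for large $t$. If $\|u(t)\|_{L^\infty}\to0$, then (B) fails and $J=2(1+\alpha)I_3$, which gives $I_3>0$ and \eqref{sumrule}. This proves Theorem \ref{dich}. It also shows that $I_1\geq0$ implies $\mathcal S(u_0)<0$, and Theorem \ref{main} follows.

The set $\{\mathcal S<0\}$ is open in $H^{s_*}$ by upper semicontinuity. It contains $\{I_3<0\}$ because $\mathcal S\leq I_3$. It also contains the Schwartz functions with positive integral, which are dense in $H^{s_*}$. Proposition \ref{negative} now gives the corollary.
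\end{proof}

\section{Appendix: Weights, primitives and profiles}\label{appendix}

We call a smooth function $g>0$ a \emph{weight} if $|g^{(j)}|\leq C_jg$ for all $j$ and $g(x)\leq C\jb{x-y}^Cg(y)$. Products, real powers and translates of weights are weights. In particular $\chi$, $\psi'$ and $\omega$ are weights. The first lemma is a weighted form of the usual commutator expansion.

\begin{lemma}\label{calculus}
Let $\sigma$ be smooth with $|\sigma^{(j)}(\xi)|\leq C_j\jb\xi^{\mu-j}$, and let $T_j$ be the multiplier with symbol $\sigma^{(j)}$. Let $g$ and $h$ be weights, let $k\geq0$ be an integer, and suppose that $|f^{(j)}|\leq C_jg$ for all $j\geq k$. Then
\[
\Big\|h\Big(T_0(fu)-\sum_{j<k}\frac{(-i)^j}{j!}f^{(j)}T_ju\Big)\Big\|\lesssim\|hgu\|_{H^{\mu-k}} .
\]
The constant depends only on those in the hypotheses.
\end{lemma}

\begin{proof}
Let $K$ be the convolution kernel of $T_0$. By Taylor's formula, the operator that takes $hgu$ to the function on the left has kernel $(y-x)^kK(x-y)q(x,y)$, where $q$ and each of its derivatives are bounded by a multiple of a power of $\jb{x-y}$. Up to a constant factor, $x^kK$ is the kernel of $T_k$. The part of the operator with $|x-y|\lesssim1$ is thus a pseudodifferential operator of order $\mu-k$, and it maps $H^{\mu-k}$ to $L^2$. The kernel of the remaining part is smooth and decays rapidly in $|x-y|$ together with all its derivatives. So that part maps every Sobolev space to $L^2$.
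\end{proof}

\begin{lemma}\label{lemF}
If $f\in F^{s_*}$, then $\int|x|f^2<\infty$. The improper integral $\int_x^\infty f$ converges and defines a bounded continuous function of $x$. Its limit at $-\infty$ exists and depends continuously on $f$.
\end{lemma}

\begin{proof}
By density it is enough to bound $\int\jb xf^2$ and $\sup_x|\int_x^\infty f|$ for Schwartz functions. Multiplication by $x/\jb x$ is bounded on $H^{s_*}$, so
\[
\int\frac{x^2}{\jb x}f^2\lesssim\|xf\|_{H^{-s_*}}\|f\|_{H^{s_*}} .
\]
Next split $f=f_0+f_1$ smoothly into frequencies $|\xi|\leq2$ and $|\xi|\geq1$. Then $\|f_0\|_{L^1}\lesssim\|\jb xf_0\|\lesssim\|f\|_{F^{s_*}}$, and $\|\partial_x^{-1}f_1\|_{L^\infty}\lesssim\|\partial_x^{-1}f_1\|_{H^1}\lesssim\|f\|$.
\end{proof}

The last lemma is a version of the concentration-compactness principle of Lions \cite{Li}.

\begin{lemma}\label{profiles}
Let $f_n$ be real and bounded in $H^{s_*}$, and let $\varphi_n:\R\to[0,1]$ satisfy $\|\varphi_n'\|_{L^\infty}\to0$. After passing to a subsequence, there are points $x_n^j$, $j\geq1$, such that $f_n(\cdot+x_n^j)\rightharpoonup V^j$ in $H^{s_*}$, $\varphi_n(x_n^j)\to\lambda_j$, and
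\begin{gather*}
\sum_j\|V^j\|^2\leq\liminf\|f_n\|^2,\qquad
\sum_j\lambda_j\|D^{s_*}V^j\|^2\leq\liminf\int\varphi_n|D^{s_*}f_n|^2,\\
\sum_j\lambda_j\int(V^j)^3=\lim\int\varphi_nf_n^3,\qquad|V^1(0)|\geq\frac12\limsup\|f_n\|_{L^\infty}.
\end{gather*}
\end{lemma}

\begin{proof}
Since $s_*>1/2$, weak convergence in $H^{s_*}$ implies locally uniform convergence. Suppose that $x_n^1,\dots,x_n^{j-1}$ have been chosen. Let $\eta_j$ be the supremum of $\limsup|f_n(y_n)|$ over all sequences with $|y_n-x_n^k|\to\infty$ for $k<j$. Choose such a sequence $x_n^j$ and a subsequence along which the limits $V^j$ and $\lambda_j$ exist and $|V^j(0)|\geq\eta_j/2$. At the end take a diagonal subsequence.

For fixed $j_0$ and $A$, the intervals $[x_n^j-A,x_n^j+A]$, $j\leq j_0$, are disjoint when $n$ is large. Weak lower semicontinuity on these intervals gives the first two inequalities. It also gives $\sum_j\|V^j\|_{H^{s_*}}^2<\infty$, so $\eta_j\to0$. Outside the intervals, the supremum of $|f_n|$ is at most $\eta_{j_0+1}$ in the limit $n\to\infty$ followed by $A\to\infty$. This region therefore contributes $O(\eta_{j_0+1})$ to the cubic term. Letting $j_0\to\infty$ completes the proof.
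\end{proof}

\end{document}
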